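\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title[Failure of $C^0$-fragmentation]{Failure of $C^0$-fragmentation for Hamiltonian diffeomorphisms in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
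We prove that the $C^0$-fragmentation property, which holds for Hamiltonian diffeomorphisms of surfaces, fails on every closed symplectic manifold of dimension at least four. On tori, and on products of a sphere with a surface of positive genus, even the number of factors is unbounded on every $C^0$-neighbourhood of the identity. On these products the obstruction is the Hofer geometry of the sphere. We obtain it by comparing families of disjoint symplectic spheres in a ruled surface with configurations of points in its base.
\end{abstract}

\subjclass[2020]{Primary 53D35; Secondary 57R17, 57S05}
\keywords{$C^0$ symplectic topology; fragmentation; Hofer norm; ruled surfaces}

\maketitle
\tableofcontents

\section{Introduction}

\paragraph{\bf Background.}
Many questions about transformation groups are reduced to local ones by writing a map as a product of maps with small supports. Let $(M,\om)$ be a closed connected symplectic manifold and let $\mU$ be a finite open cover of $M$. Banyaga~\cite{Ban78} proved that every $\phi\in\Ham(M)$ is a product $\psi_1\cdots\psi_N$ in which each factor is generated by a Hamiltonian with compact support in a member of $\mU$. The least such $N$ is the \emph{fragmentation norm} $|\phi|_\mU$. If $\phi$ is $C^1$-close to the identity, the number of factors can be bounded and the factors can be chosen close to the identity.

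The $C^0$-fragmentation problem asks whether this remains true in the uniform topology. Fix a Riemannian distance $d$ on $M$ and put $\|\phi\|_0=\max_p d(p,\phi(p))$. The problem has a weak and a strong form.
\begin{itemize}
\item[(F1)] For every $\mU$, the norm $|\cdot|_\mU$ is bounded on some $C^0$-neighbourhood of the identity in $\Ham(M)$.
\item[(F2)] For every $\mU$ there is an $N$ such that, for every $\epsilon>0$, each element of some $C^0$-neighbourhood of the identity in $\Ham(M)$ is a product of $N$ factors as above with $\|\psi_i\|_0<\epsilon$.
\end{itemize}
These statements are modelled on the theorems of Edwards and Kirby~\cite{EK71} for homeomorphisms and of Fathi~\cite{Fa80} for measure preserving homeomorphisms. On surfaces they hold, by work of Le Roux~\cite{LR10}, Entov, Polterovich and Py~\cite{EPP12}, Seyfaddini~\cite{Sey13} and Serraille~\cite{Ser24}. Fragmentation results of this kind are used to prove the $C^0$-continuity of quasimorphisms and of spectral invariants~\cite{EPP12,Sey13}, and they enter the proof of the simplicity conjecture~\cite{CGHS24}.

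In higher dimensions, continuity results have been obtained by other means, as in~\cite{BHS21}, and little is known about the local $C^0$-structure of $\Ham(M)$; see~\cite{AMW25} for a recent account. As far as we know, neither (F1) nor (F2) has been decided for any closed manifold of dimension at least four.

\paragraph{\bf Main results.}
We answer both forms of the problem in the negative. For $f\in\Ham(S^2)$ let
\[
\rho(f)=\inf\int_0^1\max H_t\,dt,\qquad \|f\|_H=\inf\int_0^1(\max H_t-\min H_t)\,dt,
\]
where the infima run over the Hamiltonians of mean zero with time-one map $f$. Thus $\|f\|_H$ is the Hofer norm and $\rho(f)\geq0$ is its one-sided version~\cite{McD02}.

\begin{theorem}\label{thm:ruled}
Let $\Sigma$ be a closed surface of positive genus and equip $\Sigma\times S^2$ with a product symplectic form. Let $\mU$ be a finite cover by sets $D_i\times S^2$, where each $D_i$ is the interior of a smoothly embedded closed disc. There is a constant $C$ such that, for every $f\in\Ham(S^2)$, the number $N=|\id\times f|_\mU$ satisfies
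\[
\rho(f)+\rho(f^{-1})\leq Ce^{CN}\qquad\text{and}\qquad N\leq C(1+\|f\|_H).
\]
Moreover, $|\id\times f_k|_\mU\to\infty$ for a sequence of maps $f_k$ which are supported in discs shrinking to a point and have vanishing Calabi invariant. In particular, \textup{(F1)} fails for $\Sigma\times S^2$.
\end{theorem}

There are counterexamples to (F1) in every dimension $2n\geq4$.

\begin{theorem}\label{thm:tori}
Let $n\geq2$ and let $\mU$ be a finite cover of the standard symplectic torus $T^{2n}=\R^{2n}/\Z^{2n}$ by interiors of smoothly embedded closed balls. There is a constant $C$ with the following property. If $G\colon T^{2n-2}\to\R$ is supported in the ball of radius $1/4$ about the origin and has time-one map $g$, then
\[
\Big|\int_{T^{2n-2}}G\,\om^{n-1}\Big|\leq C\big(1+|\id_{T^2}\times g|_\mU\big)^2.
\]
In particular, \textup{(F1)} fails for $T^{2n}$.
\end{theorem}

The strong form fails on every manifold. An \emph{$\epsilon$-fragmentation of length $N$} of $\phi$ is a factorization $\phi=\psi_1\cdots\psi_N$ into symplectomorphisms whose supports have diameter less than $\epsilon$, such that $\|\psi_1\cdots\psi_i\|_0<\epsilon$ for $1\leq i\leq N$.

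\begin{theorem}\label{thm:all}
Let $(M,\om)$ be a closed symplectic manifold of dimension at least four. There exist $\epsilon>0$ and autonomous Hamiltonian diffeomorphisms $\phi_k$ with $\|\phi_k\|_0\to0$ such that every $\epsilon$-fragmentation of $\phi_k$ has length at least $k$. In particular, \textup{(F2)} fails for $(M,\om)$.
\end{theorem}

\begin{remark}
Each of our examples is the time-one map of a flow which stays $C^0$-close to the identity at all times. So a small isotopy to the identity does not suffice for fragmentation.
\end{remark}

Our approach has a loose parallel in the work of Anjos, K\k{e}dra and Pinsonnault~\cite{AKP23}. They study symplectic balls in $\C P^2$ by trading them for symplectic spheres, passing to the almost complex structures for which these spheres are holomorphic, and comparing the result with a configuration space of points. We consider a \emph{wall}, that is, a one-parameter family of disjoint symplectic spheres in a ruled surface. A suitable almost complex structure turns the wall into an arc of points in the base of a ruling. The information lost in this passage is the parametrization of the spheres, an element of $\Ham(S^2)$, and we show that it is bounded by the area of the base.

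\begin{theorem}\label{thm:intro-wall}
If a symplectic embedding of a wall into $\Delta\times S^2$, where $\Delta$ is a disc, is the identity at one end and $\id\times f$ at the other, then $\rho(f)+\rho(f^{-1})$ is at most the area of $\Delta$.
\end{theorem}

The precise statement is Theorem~\ref{thm:hofer}. A fragmentation of $\id\times f$ produces such an embedding: we lift the factors to a covering space and discard those lying on one side. If the pointwise estimate behind Theorem~\ref{thm:intro-wall} is replaced by its average, one obtains a comparison of a Calabi invariant with a volume. This weaker comparison, Theorem~\ref{thm:volume}, needs no holomorphic spheres and holds in all dimensions. It leads to Theorems~\ref{thm:tori} and~\ref{thm:all}.

Several ingredients come from earlier work. The regions on the two sides of a wall are close relatives of the quasi-cylinders of Lalonde and McDuff~\cite{LM95}. The relation between the area of a fibration and the Hofer norm of its holonomy is due to Polterovich~\cite{Po01} and McDuff~\cite{McD02}. When $M$ has no useful covering space we pull small maps back by an immersion, as in Kirby's torus trick~\cite{Ki69}, and we bound an action by the Lagrangian rigidity argument of Benci and Sikorav~\cite{Si89}.

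Theorem~\ref{thm:ruled} suggests a statement about the $C^0$-closure $\overline{\Ham}$ of the Hamiltonian group in the group of homeomorphisms.

\begin{conjecture}
Let $\Sigma$ and $\mU$ be as in Theorem~\ref{thm:ruled}. For some $f\in\overline{\Ham}(S^2)$, the map $\id\times f$ is not a product of elements of $\overline{\Ham}(\Sigma\times S^2)$ supported in members of $\mU$.
\end{conjecture}

The elements which can be fragmented with respect to every cover form a nontrivial normal subgroup. The conjecture would therefore imply that $\overline{\Ham}(\Sigma\times S^2)$ is not simple; compare the questions in~\cite{CGHS24}. Our method does not prove it, because smooth approximations of $\id\times f$ need not be product maps.

\paragraph{\bf Organization of the paper.}
Section~\ref{sec:walls} states the two estimates for walls and deduces Theorems~\ref{thm:ruled} and~\ref{thm:tori} from them. The estimates are proved in Sections~\ref{sec:spheres} and~\ref{sec:volume}. Section~\ref{sec:all} contains the construction along immersions and the proof of Theorem~\ref{thm:all}.

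\section{Fragmentations and walls}\label{sec:walls}

\subsection{General setting}
Hamiltonian vector fields are defined by $\iota_{X_H}\om=dH$, and products of maps are compositions. We denote the area form of $S^2$ by $\sigma$. After rescaling we may assume that its total area is one. Let $u\colon S^2\to[0,1]$ be the height function, normalized so that $\{u\leq s\}$ has area $s$. To obtain examples with vanishing Calabi invariant we use the homogenized spectral invariants of links of parallel circles.

\begin{theorem}[\cite{CGHMSS22,PS23}]\label{thm:links}
For each $k\geq1$ there is a function $\mu_k\colon\Ham(S^2)\to\R$ such that $\mu_k\leq\rho$ and
\[
\mu_k(f)=\frac1k\sum_{i=1}^k h\Big(\frac{i}{k+1}\Big)
\]
whenever $f$ is the time-one map of a Hamiltonian $h\circ u$ of mean zero.
\end{theorem}

\begin{corollary}\label{cor:fk}
For $k\geq2$ there is an $f_k\in\Ham(S^2)$, supported in the disc $\{u<2/(k+1)\}$ and with vanishing Calabi invariant, such that $\rho(f_k)\geq k$.
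\end{corollary}

\begin{proof}
Take $h$ with support in $(0,2/(k+1))$, with integral zero and with $h(1/(k+1))=k^2$.
\end{proof}

\subsection{The main geometric results}

\begin{theorem}\label{thm:hofer}
Let $\Delta$ be a closed disc with an area form, and give $\Delta\times S^2$ the product form. Let $c\subset\Delta$ be an embedded arc which meets $\partial\Delta$ transversally and exactly in its endpoints $z_0,z_1$. Let $\Psi$ be a symplectic embedding of a neighbourhood of $c\times S^2$ into $\Delta\times S^2$. Suppose that $\Psi=\id$ near $\{z_0\}\times S^2$ and $\Psi=\id\times f$ near $\{z_1\}\times S^2$. Then
\[
\rho(f)+\rho(f^{-1})\leq\area(\Delta).
\]
\end{theorem}

For the second result, let $V$ be a closed connected oriented manifold of dimension $2n-2\geq2$, and let $I$ be an open interval containing $0$. Let $\Omega$ be any symplectic form on
\[
X=\R\times I\times V .
\]
It need not be a product form, and we orient $X$ by $\Omega^n$. We write $x,y$ for the first two coordinates and put
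\[
V_x=\{x\}\times\{0\}\times V,\qquad W=\R\times\{0\}\times V,\qquad W_{ab}=[a,b]\times\{0\}\times V.
\]

\begin{theorem}\label{thm:volume}
Let $G\colon X\to\R$ be a function whose Hamiltonian vector field is tangent to every $V_x$, and let $g_t$ be its flow on $W$. Let $\Psi$ be a symplectic embedding of a neighbourhood of $W$ into $X$ which equals $g_1$ on $V_x$ for $x\leq a$ and the identity on $V_x$ for $x\geq b$. Let
\[
h\colon[0,1]\times W_{ab}\to X
\]
be a smooth homotopy from the inclusion to $\Psi$ which equals $g_t$ on $V_a$, is stationary on $V_b$, and has image in a compact set $K$. Suppose that $G(a,0,v)=0$, and let
\[
\kappa=\int_{[0,1]\times[a,b]\times\{(0,v)\}}h^*\Omega
\]
be the area swept by the arc $[a,b]\times\{(0,v)\}$. Then
\[
n\,\Big|\int_{V_a}(G-\kappa)\,\Omega^{n-1}\Big|\leq2\int_K\Omega^n .
\]
\end{theorem}

\begin{remark}\label{rem:homotopy}
In our applications $\Psi=g_1$ for $x\leq a+1$, and the points involved are joined by distinguished geodesics. These are either short geodesics or projections of straight segments. Let $h^0$ be the geodesic homotopy from the inclusion to $\Psi$. Choose $\beta\colon\R\to[0,1]$ with $\beta(a)=1$ and $\beta(x)=0$ for $x\geq a+1/2$. We let $h_t(p)$ be the point with parameter $\beta(x(p))$ on the geodesic from $h^0_t(p)$ to $g_t(p)$. This homotopy has the required behaviour on $V_a$ and $V_b$. If $G$ vanishes near the arc $[a,b]\times\{(0,v)\}$, then $h=h^0$ along this arc and its endpoints do not move.
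\end{remark}

\subsection{Cutting off a product in a covering space}\label{sec:cover}
Let $M=B\times P$, where $B$ is a flat torus or a hyperbolic surface and $P$ is a sphere or a point. The metric on $B$ need not be related to the symplectic form. Suppose that every member of $\mU$ has the form $D\times P$, with $D$ the interior of a smoothly embedded closed ball. Choose $R$ which bounds the diameters of the lifts of these balls to the universal cover $\wt B$.

Let $\phi=\psi_1\cdots\psi_N$ with $N\geq1$, where $\psi_i$ has compact support in $U_i\in\mU$. Let $\wt\psi_i$ be the map of $\wt B\times P$ which acts as $\psi_i$ on each lift of $U_i$ and is the identity elsewhere. Put $\wt\phi=\wt\psi_1\cdots\wt\psi_N$. Given a $1$-Lipschitz function $x\colon\wt B\to\R$, let $\theta_i$ be equal to $\wt\psi_i$ on the lifts of $U_i$ which meet $\{x\leq0\}$, and to the identity elsewhere. We call
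\[
\Psi=\theta_1\cdots\theta_N
\]
the \emph{cut-off along $x$}.

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item The map $\Psi$ equals $\wt\phi$ on $\{x\leq-NR\}$ and the identity on $\{x>R\}$. It moves the $\wt B$-coordinate of each point by at most $NR$.
\item If $B$ is hyperbolic, $\wt\phi$ is the unique lift of $\phi$ commuting with the deck transformations. If $B$ is a torus, it is the unique lift whose mean displacement in $\wt B$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Each factor moves the $\wt B$-coordinate by at most $R$. A point of $\{x\leq-NR\}$ therefore stays in $\{x\leq0\}$, where $\theta_i=\wt\psi_i$, while the factors are applied. No lift meeting $\{x\leq0\}$ meets $\{x>R\}$. This proves (1).

Each $\wt\psi_i$ commutes with the deck group, which has trivial centre in the hyperbolic case. For a torus, the mean displacement with respect to the symplectic volume is a homomorphism on the volume preserving maps commuting with the deck group. It is injective on the deck group. It vanishes on $\wt\psi_i$, since this map preserves the volume and each lift of $U_i$. This proves (2).
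\end{proof}

\subsection{Proof of Theorems \ref{thm:ruled} and \ref{thm:tori}}

\begin{proof}[Proof of Theorem \ref{thm:ruled}]
Suppose that $\id\times f=\psi_1\cdots\psi_N$ with $N\geq1$. By Lemma~\ref{lem:cover}(2), $\wt\phi=\id\times f$ on $\wt\Sigma\times S^2$. Fix $o\in\wt\Sigma$, let $x$ be the signed distance to a geodesic through $o$, and let $\Psi$ be the cut-off along $x$.

Let $\Delta$ be the closed disc of radius $2NR+1$ about $o$, and let $c$ be its diameter perpendicular to $\{x=0\}$. By Lemma~\ref{lem:cover}(1), $\Psi$ preserves the fibres over $\{|x|>NR\}$, and it maps the remaining part of $c\times S^2$ into the interior of $\Delta\times S^2$. It is the identity near one end of $c\times S^2$ and $\id\times f$ near the other. Theorem~\ref{thm:hofer} gives
\[
\rho(f)+\rho(f^{-1})\leq\area(\Delta)\leq Ce^{CN},
\]
because the area form of $\Sigma$ is bounded by a multiple of the Riemannian one. For the maps of Corollary~\ref{cor:fk} we obtain $|\id\times f_k|_\mU\to\infty$, whereas $\|\id\times f_k\|_0\to0$.

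For the upper bound on $N$, let $\beta_1,\dots,\beta_m$ be a partition of unity on $\Sigma$ with $\supp\beta_i\subset D_i$. Let $H_t$ be a Hamiltonian of mean zero generating $f$, and let $\Phi_i^t$ be the flow of $(\beta_1+\dots+\beta_i)H_t$. Thus $\Phi_0^t=\id$ and $\Phi_m^1=\id\times f$. The isotopy $(\Phi^t_{i-1})^{-1}\Phi^t_i$ is generated by $(\beta_iH_t)\circ\Phi^t_{i-1}$.

The flows $\Phi_i^t$ move the $\Sigma$-coordinate by at most a fixed multiple of $\int_0^1\max|H_t|\,dt$. If this integral is below a constant $\eta>0$, depending only on the partition of unity and the cover, then $(\beta_iH_t)\circ\Phi^t_{i-1}$ is supported in $D_i\times S^2$. In that case $|\id\times f|_\mU\leq m$. A general $f$ is a product of at most $2+\|f\|_H/\eta$ maps of this kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Use coordinates $(x_1,y_1,\dots,x_n,y_n)$, where $(x_1,y_1)$ belong to the factor $T^2$, and regard $G$ as a function on $T^{2n}$. Suppose that $\id\times g=\psi_1\cdots\psi_N$ with $N\geq1$. By Lemma~\ref{lem:cover}(2), $\wt\phi$ is the time-one map of the lift of $G$ to $\R^{2n}$.

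For $l=1,2$ let $\Psi^l=\theta_1^l\cdots\theta_N^l$ be the cut-off along $x_l$. It descends to the covering $X_l=\R^2\times T^{2n-2}$ in which only $x_l$ and $y_l$ are unwrapped. We apply Theorem~\ref{thm:volume} to $X_l$, with
\[
x=x_l,\qquad y=y_l-\tfrac12,\qquad a=-NR-1,\qquad b=R+1 .
\]
For $l=1$ the flow of $G$ is tangent to the tori $V_x$. For $l=2$ the function $G$ vanishes near $W$. In both cases we choose $v$ so that $G$ vanishes near the corresponding arc, and we take the homotopy of Remark~\ref{rem:homotopy} defined by straight segments in $\R^{2n}$. Its image lies over a rectangle whose sides are bounded by a fixed multiple of $N$. If $\kappa_1,\kappa_2$ are the swept areas, we get
\begin{equation}\label{eq:two}
\Big|\int_{T^{2n-2}}(G-\kappa_1)\,\om^{n-1}\Big|\leq C'N^2,\qquad|\kappa_2|\leq C'N^2 .
\end{equation}

We claim that $\kappa_1=\kappa_2$. Let $\lambda$ be a primitive of $\om$ on $\R^{2n}$. Since $H^1_c$ of a ball vanishes, the forms $\wt\psi_i^*\lambda-\lambda$ and $(\theta^l_i)^*\lambda-\lambda$ have primitives $s_i$ and $s_i^l$ vanishing outside the lifts of $U_i$. The functions
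\[
S=\sum_is_i\circ\wt\psi_{i+1}\cdots\wt\psi_N,\qquad S^l=\sum_is^l_i\circ\theta^l_{i+1}\cdots\theta^l_N
\]
are primitives of $\wt\phi^*\lambda-\lambda$ and $(\Psi^l)^*\lambda-\lambda$. As in Lemma~\ref{lem:cover}, $S^l=S$ on $\{x_l\leq-NR\}$ and $S^l=0$ on $\{x_l>R\}$.

The map $\wt\phi$ is the identity outside the $1/4$-neighbourhood of $\R^2\times\Z^{2n-2}$. The complement of this neighbourhood is connected, so $S$ is a constant $S_0$ there. We may choose both arcs in this complement. By Stokes' theorem, $\kappa_l$ is the increment of $S^l$ along the arc, which is $-S_0$ for both values of $l$. This proves the claim, and the inequality follows from~\eqref{eq:two}. Letting the support of $G$ shrink to a point while its integral tends to infinity shows that (F1) fails.
\end{proof}

\section{Configurations of spheres and points}\label{sec:spheres}

In this section we prove Theorem~\ref{thm:hofer}. We keep its notation and write $\om$ for the product form.

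\subsection{Almost complex structures and walls}
We use the following theorem of Gromov and McDuff. No genericity is needed in it, since the class of the fibre generates $\pi_2$ and so cannot bubble.

\begin{theorem}[\cite{Gr85,McD90}, see also \cite{McD01}]\label{thm:ruling}
Let $J$ be an almost complex structure on $T^2\times S^2$ compatible with a product symplectic form. Exactly one $J$-holomorphic sphere in the class of $\{\mathrm{pt}\}\times S^2$ passes through each point, and these spheres are the fibres of a smooth fibration over a closed surface.
\end{theorem}

\begin{proposition}\label{prop:arc}
There is a smooth fibration $\pi\colon\Delta\times S^2\to\Delta'$ over a closed disc, with symplectic fibres, such that the spheres $\{z\}\times S^2$ for $z$ near $\partial\Delta$ and the spheres $\Psi(\{z\}\times S^2)$ for $z\in c$ are fibres. The latter lie over an embedded arc $c'$ which meets $\partial\Delta'$ transversally and exactly in its endpoints.
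\end{proposition}

\begin{proof}
Embed $\Delta$ symplectically in a torus $T^2$. Consider the foliation by the spheres $\{z\}\times S^2$ near the complement of $\operatorname{int}\Delta\times S^2$, and the foliation by the spheres $\Psi(\{z\}\times S^2)$ near $\Psi(c\times S^2)$. The embedding $\Psi$ sends interior points to interior points. Hence sufficiently small neighbourhoods of these two compact sets overlap only near the ends of the wall, where the two foliations agree.

The leaves are symplectic. After shrinking the neighbourhoods, we can therefore choose a compatible $J$ on $T^2\times S^2$ for which all of them are holomorphic. By Theorem~\ref{thm:ruling} they are fibres of a smooth fibration $\pi$ by $J$-holomorphic spheres. The complement of $\Delta\times S^2$ is a union of fibres, so $\Delta\times S^2$ is one too. Its image $\Delta'$ is a compact simply connected surface with boundary, that is, a disc. Finally, $\Psi$ induces an embedding of local leaf spaces, which maps $c$ onto the arc $c'$.
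\end{proof}

The symplectic orthogonal to the fibres of $\pi$ is a connection. Parallel transport along an arc follows the characteristics of the hypersurface lying over it. The arc $c'$ cuts $\Delta'$ into two bigons $\Delta_+$ and $\Delta_-$, with vertices $z_0'$ and $z_1'$ under the fibres $\{z_0\}\times S^2$ and $\{z_1\}\times S^2$. Parallel transport from $z_0'$ to $z_1'$ along either arc of $\partial\Delta'$ is the identity of $S^2$. Parallel transport along $c'$ is $f$, because the characteristics over $c'$ are the curves $\Psi(c\times\{w\})$.

\subsection{Area and holonomy}
The following computation is that of~\cite{Po01,McD02}, adapted to bigons.

\begin{proof}[Proof of Theorem \ref{thm:hofer}]
Put $A_\pm=\frac12\int_{\pi^{-1}(\Delta_\pm)}\om^2$, so that $A_++A_-=\area(\Delta)$. Fix one of the bigons and choose a smooth map $q\colon[0,1]^2\to\Delta_\pm$ which is a diffeomorphism between the interiors, such that
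\[
q(s,0)=z_0',\qquad q(s,1)=z_1',
\]
while $q(0,\cdot)$ runs along $\partial\Delta'$ and $q(1,\cdot)$ runs along $c'$. Parallel transport along the paths $q(s,\cdot)$ defines a map $Q\colon[0,1]^2\times S^2\to\pi^{-1}(\Delta_\pm)$ with
\[
Q(s,0,w)=(z_0,w),\qquad Q(s,1,w)=(z_1,f_s(w)).
\]
Here $f_s$ is a symplectic isotopy of $S^2$ from the identity to $f$. Let $H_s$ be its Hamiltonian of mean zero.

The image of $\partial_t$ is horizontal, and parallel transport is symplectic. Hence
\[
Q^*\om=\sigma+\tau\wedge ds+B\,dt\wedge ds,
\]
where $\tau$ is a $1$-form on $S^2$ depending on $(s,t)$ and $B$ is a function. Since $Q^*\om$ is closed, we have $\tau=d_wF$ for a function $F$ of mean zero on each sphere, and
\[
B=\partial_tF+\overline B(s,t),
\]
where $\overline B$ is the mean of $B$ over the sphere. Restriction to $t=0$ gives $F(s,0,\cdot)=0$. At $t=1$ the form $Q^*\om$ restricts to $\sigma+ds\wedge d_w(H_s\circ f_s)$, so $F(s,1,\cdot)=-H_s\circ f_s$.

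Now $(Q^*\om)^2=2B\,\sigma\wedge dt\wedge ds$, and $Q$ is a diffeomorphism between the interiors. Thus there is a sign $e\in\{1,-1\}$ such that $eB\geq0$ and $e\iint\overline B\,ds\,dt=A_\pm$. It follows that
\[
eH_s\circ f_s=e\int_0^1(\overline B-B)\,dt\leq e\int_0^1\overline B\,dt,
\qquad\text{and hence}\qquad
\int_0^1\max(eH_s)\,ds\leq A_\pm .
\]
If $e=1$ this gives $\rho(f)\leq A_\pm$. If $e=-1$ it gives $\rho(f^{-1})\leq A_\pm$, since $f_s^{-1}$ is generated by $-H_s\circ f_s$. The maps $q$ for the two bigons approach $c'$ from opposite sides, so they have opposite orientations and both signs occur. Adding the two inequalities proves the theorem.
\end{proof}

\section{The volume swept by a wall}\label{sec:volume}

Theorem~\ref{thm:volume} is the combination of the next two lemmas, in which we keep its notation.

\begin{lemma}
We have $\big|\int h^*\Omega^n\big|=n\,\big|\int_{V_a}(G-\kappa)\,\Omega^{n-1}\big|$.
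\end{lemma}

\begin{proof}
Write $h^*\Omega=\Omega_t+dt\wedge\nu_t$, where $\Omega_t=h_t^*\Omega$ and $\nu_t$ is a $1$-form on $W_{ab}$. Then $\dot\Omega_t=d\nu_t$. Put $\alpha_t=\int_0^t\nu_s\,ds$, and let $\alpha$ be the resulting $1$-form on $[0,1]\times W_{ab}$. We have
\[
h^*\Omega=\Omega_0+d\alpha .
\]

Since $\Psi$ is symplectic, $\alpha_1$ is closed. It restricts to zero on $V_b$, which is a deformation retract of $W_{ab}$, so $\alpha_1=dS$ with $S|_{V_b}=0$. On $V_a$ we have $\nu_t=d(G\circ g_t)=dG$, so $S-G$ is constant there. The integral of $\alpha_1$ over the arc $[a,b]\times\{(0,v)\}$ is $\kappa$. Therefore $S(a,0,v)=-\kappa$ and
\[
S|_{V_a}=G-\kappa .
\]

As $W_{ab}$ has dimension $2n-1$, the form $\Omega_0^n$ vanishes, and $h^*\Omega^n=d\zeta$ with
\[
\zeta=\alpha\wedge\sum_{k=1}^n\binom nk(d\alpha)^{k-1}\wedge\Omega_0^{n-k}.
\]
We evaluate $\zeta$ on the four faces of $[0,1]\times W_{ab}$. On $\{0\}\times W_{ab}$ and on $[0,1]\times V_b$ the form $\alpha$ restricts to zero. On $[0,1]\times V_a$ it restricts to $t\,dG$. There $\alpha\wedge d\alpha=0$, and $dG\wedge\Omega_0^{n-1}=0$ because $\dim V_a=2n-2$. So $\zeta$ vanishes on this face too. On $\{1\}\times W_{ab}$ it restricts to $n\,dS\wedge\Omega_0^{n-1}$. Two applications of Stokes' theorem give
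\[
\int h^*\Omega^n=\pm\,n\int_{V_a}S\,\Omega^{n-1}.\qedhere
\]
\end{proof}

\begin{lemma}
We have $\big|\int h^*\Omega^n\big|\leq2\int_K\Omega^n$.
\end{lemma}

\begin{proof}
The hypersurfaces $W$ and $\Psi(W)$ are connected and properly embedded. The map $\Psi$ sends $W\setminus W_{ab}$ onto itself, preserving its orientation. The two side faces of $h$ are mapped into $V_a\cup V_b$, which has codimension two. Hence the boundary of the current defined by $h$ is $\pm(\Psi(W)-W)$.

It follows that every loop has the same intersection number with $\Psi(W)$ as with $W$, namely zero. So each of the two hypersurfaces separates $X$ into two components, and its intersection number with a transverse path is $0$ or $\pm1$.

Let $p\notin W\cup\Psi(W)$ be a regular value of $h$, and join $p$ by a generic path to a point outside $K$. The local degree of $h$ at $p$ is, up to sign, the intersection number of this path with $\Psi(W)-W$. Its absolute value is thus at most $2$. The degree vanishes outside $K$, and integrating it against $\Omega^n$ proves the lemma.
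\end{proof}

\section{Small fragmentations on closed symplectic manifolds}\label{sec:all}

Let $(M,\om)$ be a closed symplectic manifold of dimension $2n\geq4$. We replace the covering space of Section~\ref{sec:cover} by an immersed strip.

\subsection{Twists along a symplectic surface}\label{sec:twists}
By Donaldson's theorem~\cite{Do96}, $M$ contains a closed embedded symplectic surface $Z$. By the symplectic neighbourhood theorem, a neighbourhood $T$ of $Z$ is the bundle of open balls of some radius $r$ in a Hermitian vector bundle over $Z$. We may assume that the symplectic form is standard on the fibres, and that $|w|^2/2$ generates the fibrewise rotation~\cite{MS17}. For a smooth function $\chi$ with compact support in $[0,r^2)$, put
\[
G_\chi=\chi(|w|^2),\qquad E(\chi)=\int_{\C^{n-1}}\chi(|w|^2)\,\om_0^{n-1}.
\]
The flow of $G_\chi$ preserves each fibre of $T$. We denote its time-one map by $\phi_\chi$.

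\begin{lemma}\label{lem:immersion}
After decreasing $r$, there are a closed connected oriented manifold $V$ of dimension $2n-2$, a closed disc $D$, an immersion $j\colon D\times V\to M$, and open balls $B_1,\dots,B_l\subset V$ with disjoint closures, such that:
\begin{enumerate}
\item $j^{-1}(T)=D\times(B_1\cup\dots\cup B_l)$;
\item $j$ maps each $\{z\}\times B_i$ diffeomorphically onto a fibre of $T$;
\item the intersection number $V\cdot Z$ is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard relation between framed immersions and stable homotopy; compare~\cite{We66}. Since $\om(Z)>0$, some class $\xi\in H^2(M;\Z)$ is nonzero on $Z$. By Serre's finiteness theorem, stable cohomotopy agrees with cohomology after tensoring with $\Q$. Hence a nonzero multiple of $\xi$ is represented by a smooth map $M\times\R^k\to S^{k+2}$ which is constant outside a compact set.

The preimage of a regular value is a closed oriented manifold of dimension $2n-2$ with trivial normal bundle. Its projection $e$ to $M$ represents the Poincar\'e dual of that multiple of $\xi$. Let $V$ be a component with $V\cdot Z\neq0$. The bundles $TV\oplus\R^2$ and $e^*TM$ are stably isomorphic and their rank exceeds $\dim V$, so they are isomorphic. By Hirsch's theorem~\cite{Hi59}, $e|_V$ is homotopic to an immersion with trivial normal bundle.

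Make this immersion transverse to $Z$. Near each of the finitely many points of $V$ mapped to $Z$ it is then a graph over a fibre of $T$. By cutting off the function defining the graph, we arrange that it is a diffeomorphism onto a neighbourhood of zero in that fibre. Now thicken it to an immersion of $D\times V$, using unitary trivializations of $T$ near these points. This is possible after reflecting $D$ at some of them, since a framing can be given any positively oriented values near finitely many points. Properties (1) and (2) hold once $D$ and $r$ are small.
\end{proof}

Embed the annulus $S^1\times[-2,2]$ in $D$, where $S^1=\R/\Z$, and restrict $j$ to $S^1\times[-2,2]\times V$. Choose an open ball $B_0\subset V$ disjoint from the other $B_i$, and a point $v\in B_0$. Put
\[
O=S^1\times(-1,1)\times B_0,\qquad\gamma=S^1\times\{(0,v)\}.
\]
Every $G_\chi\circ j$ vanishes on $O$.

The loop $\gamma$ is isotropic, so it has a neighbourhood in $(O,j^*\om)$ symplectomorphic to a neighbourhood of $S^1\times\{0\}$ in $T^*S^1\times\C^{n-1}$. The product of $S^1$ with $n-1$ small circles is a Lagrangian torus $L\subset O$. Its first factor is a loop $C^\infty$-close to $\gamma$, and its other factors are contractible in $O$. After composing $j$ with a diffeomorphism supported in $O$, we may assume that the first factor is $\gamma$ itself. This does not change $G_\chi\circ j$. We fix a Weinstein neighbourhood $L\times U\subset O$, where $U\subset\R^n$ is an open ball of radius $r_0$ about zero.

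Let $X=\R\times(-2,2)\times V$. We also write $j$ for the induced periodic immersion $X\to M$, and we equip $X$ with the form $\Omega=j^*\om$ and the pulled back metric. By Lemma~\ref{lem:immersion}, the Hamiltonian vector field of $G_\chi\circ j$ is tangent to every $V_x$, and
\begin{equation}\label{eq:integral}
\int_{V_x}(G_\chi\circ j)\,\Omega^{n-1}=(V\cdot Z)\,E(\chi).
\end{equation}

\subsection{Cutting off a product along the immersion}
By compactness, the following holds for all sufficiently small $\epsilon$ and all $p\in X$ with $|y(p)|\leq3/2$. The immersion $j$ maps the ball of radius $10\epsilon$ about $p$ isometrically onto a geodesically convex ball in $M$, and $x$ and $y$ vary by less than $1/10$ on it.

A symplectomorphism $P$ of $M$ with $\|P\|_0<\epsilon$ then has a unique lift $\wt P\colon\{|y|\leq3/2\}\to X$ which moves points by less than $\epsilon$ and satisfies $j\wt P=Pj$. It is symplectic. It is injective on $\{|y|\leq5/4\}$, where the lift of $P^{-1}$ is a left inverse.

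\begin{proposition}\label{prop:staircase}
Suppose that $\phi$ has an $\epsilon$-fragmentation of length $N\geq1$. Then there is a symplectic embedding $\Psi\colon\{|y|\leq1\}\to X$ which moves points by less than $2\epsilon$, equals $\wt\phi$ on $\{x\leq0\}$, and is the identity on $\{x\geq N\}$.
\end{proposition}

\begin{proof}
We discard the factors one at a time as $x$ increases. Put $P_i=\psi_1\cdots\psi_i$ and $P_0=\id$. The support of $\psi_i$ lies in the open ball of radius $\epsilon$ about some point $m_i$. So the support of $\wt\psi_i$ lies in the disjoint balls of radius $\epsilon$ about the points of $j^{-1}(m_i)$, and $\wt\psi_i$ preserves each such ball that meets $\{|y|\leq1\}$.

Let $\theta_i$ be equal to $\wt\psi_i$ on those balls whose centres satisfy $x\leq N-i+1/2$, and to the identity elsewhere. Then $\Psi_i=\wt P_{i-1}\theta_i$ is a symplectic embedding of $\{|y|\leq1\}$ which moves points by less than $2\epsilon$, and
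\[
\Psi_i=\wt P_i\ \text{ for }x\leq N-i+\tfrac14,\qquad
\Psi_i=\wt P_{i-1}\ \text{ for }x\geq N-i+\tfrac34 .
\]
Define $\Psi=\Psi_i$ on the region $N-i-\frac14\leq x\leq N-i+\frac54$. Extend it by $\wt P_N=\wt\phi$ on the left and by the identity on the right. These definitions agree on the overlaps. Two points with the same image are at distance less than $4\epsilon$, so they lie in a common region of the definition and hence coincide.
\end{proof}

\subsection{The area swept by an arc}
The preimage of $L$ in $X$ is a cylinder $\wt L=\R\times T^{n-1}$, with Weinstein neighbourhood $\wt L\times U$ and canonical coordinates $(q,p)$. By periodicity, $|q_1-x|\leq C_0$ on $\wt L$ for some constant $C_0$. We now fix $\epsilon$ so small that, in addition to the earlier conditions, every path of length less than $2\epsilon$ starting on $\wt L$ stays in $\wt L\times U$ and changes $q_1$ by less than $1$. This choice does not depend on $\chi$.

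\begin{lemma}\label{lem:kappa}
Let $\Psi$ be given by Proposition~\ref{prop:staircase} for an $\epsilon$-fragmentation of $\phi_\chi$ of length $N$. The area $\kappa$ swept by the arc $[-1,N]\times\{(0,v)\}$ under the geodesic homotopy from the inclusion to $\Psi$ satisfies
\[
|\kappa|\leq r_0(N+2C_0+5).
\]
\end{lemma}

\begin{proof}
The map $\phi_\chi$ is the identity on $j(O)$. Hence $\Psi$ is the identity on the part of $\wt L$ where $q_1\notin[-C_0,N+C_0]$. It maps the remaining part into the region $-C_0-1<q_1<N+C_0+1$ of $\wt L\times U$.

Choose an integer $m$ with $N+2C_0+4\leq m\leq N+2C_0+5$. We restrict $\Psi$ to the part of $\wt L$ where $-C_0-2\leq q_1\leq m-C_0-2$ and identify the two ends. This gives a Lagrangian embedding
\[
\iota\colon L_m=(\R/m\Z)\times T^{n-1}\longrightarrow L_m\times U\subset T^*L_m
\]
homotopic to the zero section. The closed form $\iota^*(p\cdot dq)$ is cohomologous to $\xi\cdot dq$ for some $\xi\in\R^n$. Translating $\iota(L_m)$ by $-\xi$ in the fibres produces a closed exact Lagrangian submanifold of $T^*L_m$. By Gromov's theorem~\cite{Gr85}, every such submanifold meets the zero section. Therefore $\xi\in U$.

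The geodesic homotopy of the arc stays in $\wt L\times U$, and $\Psi$ fixes the rest of the line $\R\times\{(0,v)\}$. By Stokes' theorem, $|\kappa|$ is the absolute value of the integral of $\iota^*(p\cdot dq)$ over the first circle of $L_m$. Thus $|\kappa|=m|\xi_1|\leq mr_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
Consider functions $\chi$ for which $G_\chi$ is supported in a tube about $Z$ whose fibres have intrinsic diameter less than $\epsilon$. Then $\wt\phi_\chi$ agrees on $W$ with the time-one map of $G_\chi\circ j$. Suppose that $\phi_\chi$ has an $\epsilon$-fragmentation of length $N$. We may assume that $N\geq1$, and we let $\Psi$ be given by Proposition~\ref{prop:staircase}.

We apply Theorem~\ref{thm:volume} with $G=G_\chi\circ j$, $a=-1$, $b=N$ and the homotopy of Remark~\ref{rem:homotopy}. Its image lies in $K=[-2,N+1]\times[-1,1]\times V$. By~\eqref{eq:integral},
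\[
|V\cdot Z|\,|E(\chi)|\leq|\kappa|\,\Big|\int_{V_a}\Omega^{n-1}\Big|+\frac2n\int_K\Omega^n .
\]
By periodicity, the last integral is a fixed multiple of $N+3$. Together with Lemma~\ref{lem:kappa} and $V\cdot Z\neq0$, this gives
\[
|E(\chi)|\leq CN,
\]
where $C$ depends on neither $\chi$ nor $N$.

Choose $\chi_k$ with supports shrinking to $0$ and with $E(\chi_k)>Ck$. The maps $\phi_k=\phi_{\chi_k}$ preserve the fibres of tubes shrinking to $Z$, so $\|\phi_k\|_0\to0$. Every $\epsilon$-fragmentation of $\phi_k$ has length at least $k$.

Finally, suppose that (F2) holds. Apply it to a cover by sets of diameter less than $\epsilon$, and let $N$ be the resulting number of factors. For large $k$, the map $\phi_k$ is a product of $N$ factors with $\|\psi_i\|_0<\epsilon/N$. This is an $\epsilon$-fragmentation of length $N$, which is impossible for $k>N$. \qed

\begin{remark}
In dimension four, Proposition~\ref{prop:staircase} can also be combined with Theorem~\ref{thm:hofer}. Suppose that $M$ contains a symplectic product $D\times S^2$ on which $\phi=\id\times f$, as happens for $M=S^2\times S^2$. The proof of the proposition applies to the inclusion of this product. Taking for $\Delta$ a disc slightly larger than $[-1,N+1]\times[-1,1]$, we find that an $\epsilon$-fragmentation of length $N$ forces $\rho(f)+\rho(f^{-1})\leq CN$. Hence the maps of Corollary~\ref{cor:fk} give counterexamples to \textup{(F2)} on $S^2\times S^2$ with vanishing Calabi invariant.
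\end{remark}

\begin{thebibliography}{CGHMSS22}

\bibitem[AKP23]{AKP23} S. Anjos, J. K\k{e}dra and M. Pinsonnault, \emph{Embeddings of symplectic balls into the complex projective plane}, arXiv preprint, July 2023.

\bibitem[AMW25]{AMW25} M. Atallah, C. Y. Mak and W. Wu, \emph{$C^0$-rigidity of the Hamiltonian diffeomorphism group of symplectic rational surfaces}, arXiv:2508.20285.

\bibitem[Ban78]{Ban78} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. {\bf 53} (1978), 174--227.

\bibitem[BHS21]{BHS21} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. {\bf 380} (2021), 293--316.

\bibitem[CGHMSS22]{CGHMSS22} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi {\bf 10} (2022), e27.

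\bibitem[CGHS24]{CGHS24} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. (2) {\bf 199} (2024), 181--257; arXiv:2001.01792.

\bibitem[Do96]{Do96} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. {\bf 44} (1996), 666--705.

\bibitem[EK71]{EK71} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. (2) {\bf 93} (1971), 63--88.

\bibitem[EPP12]{EPP12} M. Entov, L. Polterovich and P. Py, \emph{On continuity of quasimorphisms for symplectic maps}, with an appendix by M. Khanevsky, in Perspectives in analysis, geometry, and topology, Progr. Math. 296, Birkh\"auser, 2012, 169--197.

\bibitem[Fa80]{Fa80} A. Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 13} (1980), 45--93.

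\bibitem[Gr85]{Gr85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. {\bf 82} (1985), 307--347.

\bibitem[Hi59]{Hi59} M. W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. {\bf 93} (1959), 242--276.

\bibitem[Ki69]{Ki69} R. C. Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. (2) {\bf 89} (1969), 575--582.

\bibitem[LM95]{LM95} F. Lalonde and D. McDuff, \emph{Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, part II}, Invent. Math. {\bf 122} (1995), 35--69.

\bibitem[LR10]{LR10} F. Le Roux, \emph{Simplicity of $\mathrm{Homeo}(\mathbb D^2,\partial\mathbb D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms}, J. Symplectic Geom. {\bf 8} (2010), 73--93.

\bibitem[McD90]{McD90} D. McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. {\bf 3} (1990), 679--712.

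\bibitem[McD01]{McD01} D. McDuff, \emph{Symplectomorphism groups and almost complex structures}, in Essays on geometry and related topics, Monogr. Enseign. Math. 38, 2001, 527--556.

\bibitem[McD02]{McD02} D. McDuff, \emph{Geometric variants of the Hofer norm}, J. Symplectic Geom. {\bf 1} (2002), 197--252.

\bibitem[MS17]{MS17} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd edition, Oxford Univ. Press, 2017.

\bibitem[Po01]{Po01} L. Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Lectures in Mathematics ETH Z\"urich, Birkh\"auser, 2001.

\bibitem[PS23]{PS23} L. Polterovich and E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. {\bf 159} (2023), 2483--2520.

\bibitem[Ser24]{Ser24} B. Serraille, \emph{A sharp $C^0$-fragmentation for Hamiltonian diffeomorphisms and homeomorphisms on surfaces}, arXiv preprint, 2024.

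\bibitem[Sey13]{Sey13} S. Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013), 4920--4960.

\bibitem[Si89]{Si89} J.-C. Sikorav, \emph{Rigidit\'e symplectique dans le cotangent de $T^n$}, Duke Math. J. {\bf 59} (1989), 759--763.

\bibitem[We66]{We66} R. Wells, \emph{Cobordism groups of immersions}, Topology {\bf 5} (1966), 281--294.

\end{thebibliography}

\end{document}
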